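\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage,hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{constr}[thm]{Construction}
\newcommand{\E}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cD}{\mathcal{D}}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\cut}{cut}

\title{The Threshold for Randomly Sampling Correspondence Colorings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Correspondence coloring extends ordinary and list coloring by letting each edge carry its own matching of conflicting colors. On graphs of maximum degree $\Delta$, Jerrum's coupling samples correspondence colorings with $k>2\Delta$ colors, and Delcourt, Perarnau and Postle asked whether the factor $2$ can be lowered. We determine the optimal factor, which is $1+1/e$.

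For every $\epsilon>0$ and all large $\Delta$, the Glauber dynamics has spectral gap $\Omega(1/n)$ when $k\ge(1+1/e+\epsilon)\Delta$. When $k\le(1+1/e-\epsilon)\Delta$ and $k$ is large, it can need exponential time to mix, and approximate counting is NP-hard. So the conjecture that $\Delta+2$ colors suffice is false for correspondence colorings, and the best known bound for ordinary colorings, due to Yang, is exactly the limit of arguments that extend to this setting. The hard instances differ from list-coloring instances in only a constant number of colors per vertex.
\end{abstract}

\section{Introduction}

\subsection{Background}

How many colors are needed before a uniformly random proper coloring of a graph can be sampled efficiently? Let $n$ be the number of vertices, $\Delta$ the maximum degree and $k$ the number of colors. The \emph{Glauber dynamics} repeatedly picks a random vertex and gives it a random color that conflicts with none of its neighbors. It is ergodic once $k\ge\Delta+2$, and it is conjectured to mix in $O(n\log n)$ steps throughout this range. In the other direction, approximate counting is NP-hard for even $k<\Delta$ \cite{GSV}.

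Jerrum \cite{Jer} proved rapid mixing for $k>2\Delta$. Vigoda \cite{Vig} reached $\frac{11}{6}\Delta$ using a chain that flips Kempe components. Chen, Delcourt, Moitra, Perarnau and Postle \cite{CDMPP} were the first to go below $\frac{11}{6}\Delta$, and their result also covers list colorings. Carlson and Vigoda \cite{CV} then obtained $1.809\Delta$ for $\Delta\ge125$. Very recently, Bochner-type inequalities have given $1.7408\Delta$ (Li and Oveis Gharan \cite{LO}) and $(1+1/e+\epsilon)\Delta$ (Yang \cite{Yang}), both for large $\Delta$. Bounds of the form $(1+\epsilon)\Delta$ or $\Delta+O(1)$ are known under girth assumptions \cite{CLMM,CL} and for line graphs \cite{Haqi}.

All of the improvements on $2\Delta$ for general graphs use the fact that a color means the same thing at every vertex. The couplings need this to define Kempe components, and the Bochner arguments need it to group terms by color. Jerrum's proof does not use it, and it applies unchanged to the \emph{correspondence colorings} (or DP-colorings) of Dvo\v{r}\'ak and Postle \cite{DP}. Here each vertex has its own list of $k$ colors, and each edge specifies a matching of conflicting pairs between the lists of its endpoints. In one of the two papers merged into \cite{CDMPP}, Delcourt, Perarnau and Postle asked whether the Glauber dynamics for correspondence colorings mixes rapidly with $(2-\eta)\Delta$ colors for some $\eta>0$ \cite[Question 6.2]{DPP}. They proposed the question as a way toward the $\Delta+2$ conjecture. To our knowledge, $2\Delta$ has remained the best bound.

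\subsection{Our Results}

We answer this question and find the optimal constant.

\begin{thm}\label{thm:main}
For every $\epsilon>0$ there are $\Delta_0$ and $c>0$ such that the following holds whenever $\Delta\ge\Delta_0$ and $k\ge(1+1/e+\epsilon)\Delta$. For every correspondence instance with lists of size $k$ on an $n$-vertex graph of maximum degree at most $\Delta$, the Glauber dynamics has spectral gap at least $c/n$.
\end{thm}

\begin{cor}\label{cor:main}
In the setting of Theorem~\ref{thm:main}, the mixing time is $O_\epsilon(n^2\log k)$ and also $O_{\Delta,k}(n\log n)$, and there is a fully polynomial randomized approximation scheme (FPRAS) for the number of colorings.
\end{cor}

\begin{thm}\label{thm:hard}
For every $\epsilon>0$ there is $k_0$ such that, whenever $k_0\le k\le(1+1/e-\epsilon)\Delta$, the following hold for some $c>0$, for correspondence instances with lists of size $k$ and maximum degree at most $\Delta$.
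\begin{enumerate}
\item[(i)] It is NP-hard to approximate the number of colorings within a factor $e^{cn}$.
\item[(ii)] For infinitely many $n$ there is an instance on which the Glauber dynamics is ergodic and has mixing time at least $e^{cn}$.
\end{enumerate}
\end{thm}

Thus correspondence coloring has a computational phase transition at $(1+1/e)\Delta$, and unless $\mathrm{NP}=\mathrm{RP}$ the Glauber dynamics works up to the same constant as the best possible algorithm. The hard instances are easy to color greedily, and they become list-coloring instances after $O_\epsilon(1)$ colors are deleted from each list.

We do not settle the $\Delta+2$ conjecture for ordinary colorings. For ordinary and list colorings, Theorem~\ref{thm:main} gives a new proof of Yang's bound and does not improve it. Theorem~\ref{thm:hard} shows that any further progress has to use the consistency of colors across edges.

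The constant comes from the hard-core model. A coloring is an independent set in the \emph{conflict graph} on all the colors, which has maximum degree $\Delta$. Each vertex always has at least $k-\Delta$ choices, so a single color behaves like a site of activity at most $1/(k-\Delta)$. The hard-core model changes phase at activity about $e/\Delta$, that is, at $k-\Delta=\Delta/e$.

For Theorem~\ref{thm:hard} we make both of these bounds tight at the same time. In a clique, the ordinary colors block each other perfectly, which leaves about $k-\Delta$ choices per vertex. On the same edges, a few extra colors can be matched so as to form a random bipartite conflict graph. A single clique then has two phases, and sparse links between cliques encode maximum cut.

For Theorem~\ref{thm:main} the difficulty is that the conflict graph may be an expander, with no color classes to separate. We compare the whole coloring with the hard-core model on the whole conflict graph. The two distributions are far apart, since a coloring has exactly one color per vertex, but we show that they respond in almost the same way to an external field. Up to a small error, the coloring responds to a field $\phi$ as the hard-core model responds to $\phi+\xi$, where $\xi$ is constant on each list. The correction $\xi$ need not be small, but it can only reduce the variance. The comparison assumes a bounded Poincar\'e constant $M$. Its conclusion does not depend on $M$, which lets us close an induction on $n$.

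\subsection{Further Discussion}

The closest earlier work is Yang's \cite{Yang}, from which we take the idea of importing the hard-core spectral gap of Chen, Feng, Yin and Zhang \cite{CFYZ}. Yang obtains an exact hard-core model by recoloring one color class. That step has no counterpart here, and our comparison is approximate and of a different kind.

Several other ingredients are standard. Lemma~\ref{lem:pair} is the two-vertex estimate behind the Bochner arguments of \cite{CL,LO}. The passage from additive functions to all functions follows the spectral independence method \cite{ALO,CLV}. The recursion in Lemma~\ref{lem:window} is that of Weitz \cite{Wei}, with the square-root potential used for continuum gases by Michelen and Perkins \cite{MP}. Reducing from maximum cut by means of a gadget with two phases is the scheme of Dyer, Frieze and Jerrum \cite{DFJ} and Sly \cite{Sly}.

\subsection*{Organization}

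Section~\ref{sec:prelim} collects preliminaries. Section~\ref{sec:hard} proves Theorem~\ref{thm:hard}. Section~\ref{sec:boot} derives Theorem~\ref{thm:main} from a variance bound for additive functions, which is proved in Section~\ref{sec:compare}. The appendices contain the deferred proofs.

\section{Preliminaries}\label{sec:prelim}

\subsection{Correspondence Colorings}

An \emph{instance} consists of a graph $G=(V,E)$, pairwise disjoint lists $L(v)$, and for each edge $uv$ a matching, not necessarily perfect, between $L(u)$ and $L(v)$. The union of these matchings is the conflict graph $H$. We call the vertices of $H$ \emph{colors}, and write $v(x)$ for the vertex whose list contains $x$. The open and closed neighborhoods of $x$ in $H$ are $N(x)$ and $N[x]$. We will often use that \emph{$N[x]$ contains at most one color from each list}.

A \emph{coloring} is an independent set $\sigma$ of $H$ with exactly one color $\sigma_v$ from each list, and $\mu$ is the uniform distribution on colorings. For any set $I$ of colors put
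\[
\one_x(I)=\one[x\in I],\qquad a_x(I)=\one[I\cap N(x)=\emptyset].
\]
The number of colors available to $v$ is $\ell_v(\sigma)=\sum_{x\in L(v)}a_x(\sigma)$.

An instance has \emph{slack} $s$ if $|L(v)|\ge\deg(v)+s$ for all $v$. Conditioning on the colors of some vertices, which we call \emph{pinning}, gives an instance on the remaining vertices that again has slack $s$. Given the colors of all other vertices, $\sigma_v=x$ has probability $a_x/\ell_v\le1/s$. Therefore
\begin{equation}\label{eq:basic}
\mu(S\subseteq\sigma)\le s^{-|S|},\qquad \mu(\sigma\cap A=\emptyset)\ge e^{-2|A|/s},
\end{equation}
where the second bound holds if $A$ has at most $s/2$ colors from each list.

If $s\ge2$, the Glauber dynamics is ergodic. Indeed, to reach a target coloring, treat the vertices in turn, and before giving a vertex its target color, move each conflicting neighbor to another available color.

\subsection{Poincar\'e Inequalities}

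Let $P_v$ be the conditional expectation given all colors except $\sigma_v$, and set $D_v=\mathrm{Id}-P_v$ and $\cD=\sum_vD_v$. Let $\sigma^v$ be the result of resampling the color of $v$, so that $(\sigma,\sigma^v)$ is exchangeable. The Dirichlet form is $\cE_\mu(f,g)=\Cov_\mu(f,\cD g)$, and
\[
\cE_\mu(f):=\cE_\mu(f,f)=\sum_v\|D_vf\|^2=\tfrac12\sum_v\E\,(f(\sigma)-f(\sigma^v))^2 .
\]
The \emph{Poincar\'e constant} is the least $M$ with $\Var_\mu f\le M\cE_\mu(f)$ for all $f$. The spectral gap of the Glauber dynamics is $1/(Mn)$. Recall that a positive semidefinite operator $R$ has all its nonzero eigenvalues at least $c$ if and only if $\|Rf\|^2\ge c\langle f,Rf\rangle$ for all $f$.

The proofs of the next three lemmas are in Appendix~\ref{app:prelim}.

\begin{lem}\label{lem:pair}
In an instance with slack $s\ge2$, we have $\langle D_uf,D_vf\rangle\ge0$ if $u,v$ are not adjacent, and $\langle D_uf,D_vf\rangle\ge-\frac1s\|D_uf\|\|D_vf\|$ if they are. Consequently, for any $S\subseteq V$ and weights $r_v\ge0$,
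\begin{equation}\label{eq:curv}
\Big\|\sum_{v\in S}r_vD_vf\Big\|^2\ge\sum_{v\in S}\Big(1-\frac{\deg_S(v)}{s}\Big)r_v^2\|D_vf\|^2,
\end{equation}
where $\deg_S(v)$ is the number of neighbors of $v$ in $S$.
\end{lem}

Outside Section~\ref{sec:hard}, we fix $\epsilon\in(0,\frac12)$, take $\Delta$ large, and put $s=(1/e+\epsilon)\Delta$. Note that $s>\Delta/3$.

\begin{defn}
An instance is \emph{admissible} if it has maximum degree at most $\Delta$, slack $s$, and lists of size at most $3\Delta$. Let $M_n$ be the largest Poincar\'e constant of an admissible instance with at most $n$ vertices.
\end{defn}

Admissibility is preserved by pinning, and $M_1=1$. By \eqref{eq:basic}, every color of an admissible instance satisfies
\begin{equation}\label{eq:marg}
\frac{e^{-6}}{3\Delta}\le\mu(x\in\sigma)\le\frac3\Delta .
\end{equation}

\begin{lem}\label{lem:step}
There is an absolute constant $C_0\ge1$ with $M_n\le C_0M_{n-1}$ for all $n\ge2$.
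\end{lem}

\subsection{The Hard-Core Model}

Given activities $\lambda_x>0$, the hard-core model $\nu$ gives each independent set $I$ of $H$ a probability proportional to $\prod_{x\in I}\lambda_x$. It places no restriction on the number of colors from a list. For a function $F$ defined on all sets of colors, let
\[
\nabla_xF(I)=F(I\cup\{x\})-F(I\setminus\{x\}),\qquad
\cL F=\sum_x\big(\one_x-\lambda_xa_x(1-\one_x)\big)\nabla_xF .
\]
On independent sets, $-\cL$ generates the $\nu$-reversible chain in which occupied colors die at rate $1$ and unblocked colors are born at rate $\lambda_x$. Its Dirichlet form is
\[
\cE_\nu(F,F')=\Cov_\nu(F,\cL F')=\sum_x\lambda_x\E_\nu\big[a_x(1-\one_x)\nabla_xF\,\nabla_xF'\big].
\]

We use the following theorem of \cite{CFYZ}. For each $\delta>0$ there is $\gamma>0$ such that, on every $n$-vertex graph of maximum degree $D\ge3$, the Glauber dynamics of the hard-core model with uniform activity at most $(1-\delta)(D-1)^{D-1}/(D-2)^D$ has spectral gap at least $\gamma/n$. It has the following consequence.

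\begin{lem}\label{lem:hc}
There is $\gamma=\gamma(\epsilon)\in(0,1]$ such that, for large $\Delta$, if $H$ has maximum degree at most $\Delta$ and all $\lambda_x\le1/s$, then $\gamma\Var_\nu F\le\cE_\nu(F)$ for every $F$.
\end{lem}

\section{Hard Instances Below the Threshold}\label{sec:hard}

In this section we prove Theorem~\ref{thm:hard}. We may assume $\epsilon<1$. Choose $\rho>e$ and $0<\delta_0<1/(12\rho)$ such that
\begin{equation}\label{eq:rho}
(1+6\delta_0)\,\frac{\rho}{1+\rho}\,\Big(1+\frac1e-\epsilon\Big)\le1 .
\end{equation}

\subsection{The Construction}

The construction has parameters $\delta\in(0,\delta_0]$ and an integer $t\ge2$, both fixed before $k$. In this section $o(1)$ refers to $k\to\infty$. Put
\[
q=\Big\lfloor\frac{\rho k}{1+\rho}\Big\rfloor,\qquad s=k-2t-q,\qquad J=\lceil4\rho t\rceil ,
\]
so that $q/s=\rho+o(1)$.

\begin{constr}\label{con}
Let $\Gamma$ be a cubic graph with $m$ vertices. Replace each vertex $i$ of $\Gamma$ by a clique $Q_i$ with $q$ vertices. Every list has $k-2t$ \emph{ordinary} colors, $t$ \emph{positive} colors and $t$ \emph{negative} colors.

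On an edge $uv$ of a clique, match the ordinary colors by the identity. Match the positive colors of $u$ to the negative colors of $v$, and the negative colors of $u$ to the positive colors of $v$, by independent uniformly random bijections. We sample this pattern once and use it in every clique.

A \emph{link} between two cliques joins each pair of vertices independently with probability $\delta$. On each such edge it matches positive to positive and negative to negative colors by independent random bijections, and leaves the ordinary colors unmatched. We sample five links independently. We then label the edges of $\Gamma$ greedily with $1,\dots,5$ so that incident edges get different labels, and place the corresponding link on each edge, in either orientation.
\end{constr}

\begin{lem}\label{lem:ext}
For large $k$, the clique pattern and the five links can be fixed so that the following hold for every $\Gamma$.
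\begin{enumerate}
\item[(a)] The maximum degree is at most $(1+6\delta)q$.
\item[(b)] Let $S$ be a set of signed colors at distinct vertices of $Q_i$ and its three neighboring cliques, with at most $2J$ in each clique, and fix a sign. The number of colors of this sign that lie at vertices of $Q_i$ not used by $S$ and conflict with no member of $S$ is
\[
(1+o(1))\,qt\,(1-1/t)^{p}(1-\delta/t)^{p'}.
\]
Here $p$ counts the members of $S$ in $Q_i$ with the opposite sign, and $p'$ counts those outside $Q_i$ with the same sign.
\end{enumerate}
\end{lem}

\begin{proof}
With probability $1-o(1)$, all degrees in each link are at most $2\delta q$, which gives (a). In (b), the contributions of the unused vertices of $Q_i$ are independent, lie in $[0,t]$, and have mean $t(1-1/t)^p(1-\delta/t)^{p'}$. By Hoeffding's inequality their sum deviates from its mean by $q^{2/3}$ with probability $\exp(-\Omega(q^{1/3}))$. There are only $q^{O(J)}$ choices for $S$, the sign, and the labels and orientations of the three links, so a union bound applies.
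\end{proof}

By \eqref{eq:rho}, the maximum degree is at most $\Delta$. It is also at most $k-2$ for large $k$, because $6\delta<1/(2\rho)$. Hence the Glauber dynamics is ergodic on these instances.

\subsection{Two Phases}

The free energy of one clique will be governed by
\[
\Phi(\alpha,\beta)=\alpha\log\frac{e\rho}{\alpha}+\beta\log\frac{e\rho}{\beta}-\alpha\beta,\qquad\alpha,\beta\ge0 .
\]

\begin{lem}\label{lem:phi}
The function $\Phi$ has exactly two maximizers, $z^+=(\alpha_*,\beta_*)$ and $z^-=(\beta_*,\alpha_*)$, and $0<\beta_*<\alpha_*<\rho$.
\end{lem}

\begin{proof}
The maximum is attained at an interior point, where $\alpha e^{\beta}=\beta e^{\alpha}=\rho$. If $\alpha=\beta$, then $\alpha>1$ because $\rho>e$. The Hessian then has determinant $\alpha^{-2}-1<0$, so this point is a saddle. If $y=\alpha-\beta>0$, then $\alpha/\beta=e^y$, so $\beta=y/(e^y-1)$ and
\[
\log\rho=\log\frac{y}{1-e^{-y}}+\frac{y}{e^y-1}.
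\]
The right side has derivative $\frac1y\big(1-\big(\frac{y/2}{\sinh(y/2)}\big)^2\big)>0$. So $y$ is unique.
\end{proof}

For a coloring, let $y_i=(y_i^+,y_i^-)$ record the numbers of positive and negative colors used in $Q_i$. Its \emph{phase vector} $\chi\in\{+,-\}^m$ has $\chi_i=+$ exactly when $y_i^+\ge y_i^-$. Let $Z_\chi$ be the number of colorings with phase vector $\chi$, and let $\cut(\chi)$ be the number of edges $ij$ of $\Gamma$ with $\chi_i\ne\chi_j$.

\begin{prop}\label{prop:phase}
For every $\eta>0$ one can choose $\delta$ and $t$ so that the following holds for all large $k$. There are constants $C$ and $\kappa\ge1/\eta$ such that, for every cubic $\Gamma$ and every $\chi$,
\[
\big|\log Z_\chi-Cm-\kappa\cut(\chi)\big|\le\eta\kappa m .
\]
\end{prop}

\begin{proof}
Let $Z(y)$ be the number of colorings with the given counts $y=(y_i)$.

\emph{Small counts.} Suppose all counts are at most $J$. Choose the signed colors one at a time using Lemma~\ref{lem:ext}, and divide by the number of orders. The remaining vertices of $Q_i$ receive distinct ordinary colors, in $(k-2t)!/(s+y_i^++y_i^-)!$ ways. With $Z_0=(k-2t)!/s!$, we obtain
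\[
Z(y)=Z_0^m\,e^{o(1)m}\prod_i\frac{(\rho t)^{y_i^++y_i^-}}{y_i^+!\,y_i^-!}\Big(1-\frac1t\Big)^{y_i^+y_i^-}\prod_{ij\in E(\Gamma)}\Big(1-\frac\delta t\Big)^{\langle y_i,y_j\rangle}.
\]
Write $z_i=y_i/t\in[0,B]^2$, where $B=5\rho$. For large $k$, Stirling's formula gives
\begin{equation}\label{eq:free}
\log Z(y)=m\log Z_0+t\Big(\sum_i\Phi(z_i)-\delta\sum_{ij\in E(\Gamma)}\langle z_i,z_j\rangle\Big)+O(m\log t),
\end{equation}
with an implied constant that depends only on $\rho$.

\emph{Large counts.} Suppose $y_i^+>J$. We can recolor a positive vertex of $Q_i$ with an unused ordinary color in at least $Js$ ways, and each resulting coloring arises in at most $qt$ ways. Since $qt/(Js)\le\frac12$, lowering $y_i^+$ by one at least doubles $Z(y)$. The same holds for $y_i^-$. Hence $Z_\chi$ is at most $(2J+2)^{2m}$ times the largest $Z(y)$ among those $y$ with all counts at most $J$ and $\chi_i(y_i^+-y_i^-)\ge0$ for all $i$.

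\emph{Optimization.} Let $\Phi_*=\max\Phi$ and $\omega=(\alpha_*-\beta_*)^2$. On each closed half of $[0,B]^2$ cut off by the diagonal, $\Phi$ has a unique maximizer $z^\pm$. By compactness we can choose $\delta$ so small that, on each half,
\[
\Phi(z)+3\delta B\|z-z^\pm\|_1\le\Phi_*+\tfrac12\eta\omega\delta .
\]
Replacing $z_i$ by $z^{\chi_i}$ changes each of the three inner products at $i$ by at most $B\|z_i-z^{\chi_i}\|_1$. So the bracket in \eqref{eq:free} is at most
\[
m\Phi_*-\delta\sum_{ij}\langle z^{\chi_i},z^{\chi_j}\rangle+\tfrac12\eta\omega\delta m
=m\Big(\Phi_*-\tfrac32\delta(\alpha_*^2+\beta_*^2)\Big)+\delta\omega\cut(\chi)+\tfrac12\eta\omega\delta m .
\]
For the lower bound, take $y_i$ to be $tz^{\chi_i}$ rounded to integers. This attains the same expression without its last term, up to $O(m/t)$.

Set $\kappa=t\delta\omega$ and $C=\log Z_0+t\Phi_*-\frac32t\delta(\alpha_*^2+\beta_*^2)$. Finally, take $t$ so large that $\kappa\ge1/\eta$ and the $O(m\log t)$ errors total at most $\frac12\eta\kappa m$.
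\end{proof}

\subsection{Proof of Theorem~\ref{thm:hard}}

There is an absolute constant $\zeta>0$ such that it is NP-hard to estimate the maximum cut of a cubic graph on $m$ vertices within $\zeta m$ \cite{AK}. There is also an absolute constant $h>0$ and infinitely many bipartite cubic graphs in which every set $A$ of at most half the vertices has at least $h|A|$ boundary edges. Apply Proposition~\ref{prop:phase} with $\eta=\min(\zeta,h)/10$. The patterns in Construction~\ref{con} have constant size, so the instance is built from $\Gamma$ in polynomial time. It has $n=qm$ vertices.

(i) Summing over the $2^m\le e^{\eta\kappa m}$ phase vectors shows that the logarithm of the number of colorings is within $2\eta\kappa m$ of $Cm+\kappa\max_\chi\cut(\chi)$. An approximation within a factor $e^{\eta\kappa m}$ therefore determines the maximum cut within $3\eta m$, and rounding the constants $C$ and $\kappa$ costs at most a further $\eta m$.

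(ii) Let $\Gamma$ be one of the bipartite expanders, with bipartition $\chi^*$. Let $d(\sigma)$ be the Hamming distance from the phase vector of $\sigma$ to $\chi^*$. One step of the dynamics changes $d$ by at most one. If $d=m/2$, at least $hm/2$ edges are uncut, whereas $\chi^*$ and $-\chi^*$ cut every edge. Hence
\[
\mu(d=m/2)\le e^{-(h/2-3\eta)\kappa m}\min\{\mu(d<m/2),\,\mu(d>m/2)\}.
\]
One of the two sets on the right has probability at most $\frac12$, and the dynamics can leave it only by entering $\{d=m/2\}$. The conductance bound \cite[Chapter 7]{LP} now gives mixing time $e^{\Omega(n)}$. \qed

\section{Proof of Theorem~\ref{thm:main} by Bootstrapping}\label{sec:boot}

For a real function $\phi$ on colors, write $X_\phi(I)=\sum_{x\in I}\phi_x$. An instance is \emph{$\Lambda$-spectrally independent} if, for every $\phi$,
\[
\Var_\mu X_\phi\le\Lambda\sum_v\Var_\mu\phi_{\sigma_v}.
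\]
The following proposition is the heart of the proof. The point is that $\Lambda$ does not depend on $M$.

\begin{prop}\label{prop:si}
There is $\Lambda=\Lambda(\epsilon)$ such that, for every $M$ and all $\Delta\ge\Delta_0(\epsilon,M)$, every admissible instance with Poincar\'e constant at most $M$ is $\Lambda$-spectrally independent.
\end{prop}

We prove it in Section~\ref{sec:compare}. We also need a converse whose bound depends on neither $M$ nor $\Delta$.

\begin{prop}\label{prop:back}
Let $M\ge2$ and $\Delta\ge\Delta_0(M)$. If $M_n\le M$ and all admissible instances with at most $n$ vertices are $\Lambda$-spectrally independent, then $M_n\le4\cdot12^\Lambda$.
\end{prop}

\begin{proof}
Fix an admissible instance with at most $n$ vertices and a function $f$.

\emph{Passing to a sparse subgraph.} Apply spectral independence to the sum of the functions $\E[f\mid\sigma_v]$. Its covariance with $f$ is $\sum_v\Var\E[f\mid\sigma_v]$, so Cauchy--Schwarz gives
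\[
\sum_v\Var\E[f\mid\sigma_v]\le\Lambda\Var f .
\]
The same holds under every pinning. Let $S$ contain each vertex independently with probability $\theta$, and let $g(\theta)=\E\Var(f\mid\sigma_{V\setminus S})$. By Russo's formula and the law of total variance,
\[
\theta g'(\theta)=\E\sum_{v\in S}\Var\big(\E[f\mid\sigma_{V\setminus S},\sigma_v]\,\big|\,\sigma_{V\setminus S}\big)\le\Lambda g(\theta).
\]
Hence $\Var f=g(1)\le12^\Lambda g(1/12)$. It remains to show that $g(1/12)\le4\cE_\mu(f)$.

\emph{Handling high degrees.} Fix $S$. Call $v\in S$ \emph{bad} if $\deg_S(v)>\Delta/6$, so that the other vertices have $\deg_S(v)\le s/2$. Let $b=\lceil6M\rceil$, and let $B_j$ be the set of vertices within distance $j$ of a bad vertex in $G[S]$. Put $r_v=M$ on $B_b$ and $r_v=1$ on $S\setminus B_b$, and let $R=\sum_{v\in S}r_vD_v$.

For $0\le j<b$, split $R$ into its parts on $B_j$ and on $S\setminus B_j$, and expand $\|Rf\|^2$.
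\begin{itemize}
\item Pinning outside $B_j$ leaves Poincar\'e constant at most $M$. So the first part contributes at least $M\sum_{v\in B_j}\|D_vf\|^2$.
\item By \eqref{eq:curv}, the second part contributes at least $\frac12\sum_{v\in S\setminus B_j}r_v^2\|D_vf\|^2$.
\item By Lemma~\ref{lem:pair}, the cross terms cost at most $\frac{M^2}{s}(\|D_uf\|^2+\|D_vf\|^2)$ for each edge $uv$ between the two parts.
\end{itemize}
Such an edge lies inside $B_b$, and it joins the two parts for only one value of $j$. After averaging over $j$, the coefficient of $\|D_vf\|^2$ is at least $M-M^2\Delta/(bs)\ge M/2$ for $v\in B_b$, and at least $\frac12$ for the other $v\in S$. Thus $\|Rf\|^2\ge\frac12\langle f,Rf\rangle$ for every $f$. The kernel of $R$ consists of the functions of $\sigma_{V\setminus S}$, so
\[
\E\Var(f\mid\sigma_{V\setminus S})\le2\sum_{v\in S}r_v\|D_vf\|^2 .
\]

For $\theta=1/12$, Hoeffding's inequality shows that a given vertex lies in $B_b$ with probability at most $(\Delta+1)^be^{-\Delta/72}$. This is at most $1/M$ for large $\Delta$. Averaging over $S$ gives $g(1/12)\le4\cE_\mu(f)$.
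\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
If $k>3\Delta$, the slack exceeds $2\Delta$, and \eqref{eq:curv} gives Poincar\'e constant at most $2$. Otherwise the instance is admissible. Put $M_*=4\cdot12^\Lambda$ and $M=C_0M_*$, and take $\Delta$ large enough for both propositions with this $M$.

We show by induction that $M_n\le M_*$, starting from $M_1=1$. If $M_{n-1}\le M_*$, then $M_n\le M$ by Lemma~\ref{lem:step}. Proposition~\ref{prop:si} then gives $\Lambda$-spectral independence for all admissible instances with at most $n$ vertices, and Proposition~\ref{prop:back} gives $M_n\le M_*$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
The transition matrix is positive semidefinite and there are at most $k^n$ colorings, so the gap gives mixing time $O_\epsilon(n^2\log k)$ \cite[Chapter 12]{LP}. The proof above bounds the Poincar\'e constant under every pinning. Marginals under pinnings are at least $e^{-6}/k$, so self-reducibility gives an FPRAS.

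Applied to $X_\phi$, the Poincar\'e inequality also gives spectral independence under every pinning. Chen, Liu and Vigoda \cite[Theorem 1.12]{CLV} prove $O(n\log n)$ mixing on bounded-degree graphs when, under all pinnings, the dynamics is ergodic, positive marginals are bounded below, and spectral independence holds. Their result applies to general Markov random fields \cite[Section 2.2]{CLV2}, and so to our instances.
\end{proof}

\section{Comparison with the Hard-Core Model}\label{sec:compare}

In this section we prove Proposition~\ref{prop:si}. Fix $M$ and consider admissible instances with Poincar\'e constant at most $M$. The symbols $O(\cdot)$ and $o(\cdot)$ refer to $\Delta\to\infty$. They are uniform over such instances and over the vectors $\phi,\psi$ below, but may depend on $\epsilon$, $M$ and any quantity declared fixed. For functions on colors we use the norm $\|\phi\|^2=\Delta^{-1}\sum_x\phi_x^2$.

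Define $\lambda_v$ and the function $U_v$ by
\[
\lambda_v=\E_\mu[1/\ell_v]\in\Big[\frac1{3\Delta},\frac1s\Big],\qquad\frac1{\ell_v}=\lambda_v(1+U_v).
\]
Let $\nu$ be the hard-core model on $H$ with activities $\lambda_x=\lambda_{v(x)}$. Note that
\begin{equation}\label{eq:lin}
\cE_\mu(X_\phi)\le3\|\phi\|^2,\qquad\cE_\nu(X_\phi)\le3\|\phi\|^2 .
\end{equation}

We have $\E U_v=0$ and $|U_v|\le9$. Recoloring a neighbor of $v$ changes $U_v$ by at most $27/\Delta$, and recoloring any other vertex does not change it. So the Poincar\'e inequality gives, for all real numbers $c_v$,
\begin{equation}\label{eq:U}
\E_\mu U_v^2=O(1/\Delta),\qquad\Var_\mu\Big(\sum_vc_vU_v\Big)=O\Big(\sum_vc_v^2\Big).
\end{equation}

\subsection{The Two Models Agree on Windows}

An \emph{$m$-window} is a set of colors contained in the union of $m$ sets of the form $N[x]$. It has at most $m(\Delta+1)$ colors, and at most $m$ from each list.

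\begin{lem}\label{lem:window}
For fixed $m$ and every $m$-window $W$, the laws of $\sigma\cap W$ under $\mu$ and of $I\cap W$ under $\nu$ are at total variation distance $o(1)$.
\end{lem}

\begin{proof}
\emph{Empty windows.} For an $m$-window $A$ and a color $x\notin A$, let $p_x^A$ and $\tilde p_x^A$ be the probabilities that $x$ is used, under $\mu$ and $\nu$ respectively, given that no color of $A$ is used. Both are at most $1/(s-m)$. List $N(x)\setminus A$ as $y_1,\dots,y_d$, and let $A_i=A\cup\{y_1,\dots,y_{i-1}\}$. Each $A_i$ is an $(m+1)$-window.

Forbidding $A$ removes at most $m$ available colors from $v=v(x)$. Therefore
\[
p_x^A=\lambda_x\,\E_\mu\big[a_x(1+U_v)\,\big|\,\sigma\cap A=\emptyset\big]+O(\Delta^{-2}).
\]
The conditioning event has probability $\Omega(1)$ by \eqref{eq:basic}, so by \eqref{eq:U} the term $U_v$ contributes $o(1)$ to the expectation. The conditional expectation of $a_x$ is $\prod_i(1-p_{y_i}^{A_i})$. Hence
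\[
\Delta p_x^A=\Delta\lambda_x\exp\Big(-\sum_ip_{y_i}^{A_i}\Big)+o(1).
\]
The same relation holds for $\tilde p$, because $\tilde p_x^A=\frac{\lambda_x}{1+\lambda_x}\prod_i(1-\tilde p_{y_i}^{A_i})$.

In the variables $u=\sqrt{\Delta p}$, this is the map $(u_i)\mapsto\sqrt{\Delta\lambda_x}\,e^{-z/2}$, where $z=\Delta^{-1}\sum_iu_i^2$. Since $d\le\Delta$, its gradient has $\ell^1$ norm at most
\[
\sqrt{\Delta\lambda_x\,ze^{-z}}\le\sqrt{\Delta/(es)}=(1+e\epsilon)^{-1/2}.
\]
Let $b_m$ be the limit superior, as $\Delta\to\infty$, of the supremum of $|\sqrt{\Delta p_x^A}-\sqrt{\Delta\tilde p_x^A}|$ over all instances, $m$-windows $A$ and colors $x\notin A$. Then $b_m\le2$ and $b_m\le(1+e\epsilon)^{-1/2}b_{m+1}$ for all $m$, so $b_m=0$. Revealing the colors of a window one at a time now gives
\begin{equation}\label{eq:empty}
\mu(\sigma\cap A=\emptyset)=\nu(I\cap A=\emptyset)+o(1).
\end{equation}

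\emph{Occupied colors.} Fix $j$, and let $S\subseteq W$ be an independent set of $j$ colors from distinct lists. The set $A=W\cup\bigcup_{x\in S}N[x]$ is an $(m+j)$-window, and
\[
\nu(I\cap W=S)=\nu(I\cap A=\emptyset)\prod_{x\in S}\lambda_x .
\]
Consider the colorings $\sigma$ that avoid $A$ and have $|U_{v(x)}|\le\Delta^{-1/4}$ for all $x\in S$. By \eqref{eq:U} and \eqref{eq:empty}, they have probability $\nu(I\cap A=\emptyset)+o(1)$. Giving each $v(x)$ the color $x$ turns such a $\sigma$ into a coloring that meets $W$ in exactly $S$. The number of colorings with the same image as $\sigma$ is at most
\[
\prod_{x\in S}(\ell_{v(x)}(\sigma)+j)=(1+o(1))\prod_{x\in S}\lambda_x^{-1}.
\]
Hence $\mu(\sigma\cap W=S)\ge\nu(I\cap W=S)-o(\Delta^{-j})$.

There are $O(\Delta^j)$ such sets $S$. Under $\nu$, the set $I\cap W$ has two colors from one list with probability $O(1/\Delta)$, and more than $J$ colors with probability $O(1/J)$. So the total variation distance is $O(1/J)+o(1)$ for every fixed $J$.
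\end{proof}

Under either model, a given set of $i$ colors is used with probability at most $s^{-i}$. So the number $K$ of used colors in a window $W$ satisfies
\begin{equation}\label{eq:tail}
\E\,2^{K}\le e^{|W|/s}.
\end{equation}
Call a function $G$ on the subsets of an $O(1)$-window \emph{tame} if $|G(S)|\le C(1+|S|)^C$ with $C=O(1)$. We also regard $G$ as the function $I\mapsto G(I\cap W)$. By Lemma~\ref{lem:window} and \eqref{eq:tail}, tame functions satisfy $\E_\mu G=\E_\nu G+o(1)$.

A tame $G$ changes when $u$ is resampled only if the old or the new color of $u$ lies in $W$. By exchangeability, we may assume it is the old one at the cost of a factor $2$, and there are $K$ such vertices $u$. Together with \eqref{eq:tail} and Cauchy--Schwarz, this gives three bounds, valid for any vertex $v$.
\begin{enumerate}
\item[(T1)] $\cE_\mu(G)=O(1)$.
\item[(T2)] $\cE_\mu(G)=o(1)$ if $G$ vanishes unless $\sigma_v\in W$. Indeed, every contributing $\sigma$ then has $\sigma_v\in W$, which has probability $O(1/\Delta)$.
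\item[(T3)] $\sum_u\E\big[U_v(\sigma^u)^2(G(\sigma)-G(\sigma^u))^2\big]=o(1)$. Indeed, $U_v$ is bounded, changes by $O(1/\Delta)$ in one step, and satisfies \eqref{eq:U}.
\end{enumerate}

\subsection{Sums over Trees}

Let $T$ be a tree with root $o$ and $|T|$ nodes. A \emph{placement} of $T$ is a map $h$ from nodes to colors such that $h(t')\in N[h(t)]$ whenever $t$ and $t'$ are adjacent. Its window is $W_h=\bigcup_tN[h(t)]$. Given a function $\psi$ on colors, a \emph{$T$-sum} is a function of the form
\[
F(I)=\Delta^{-|T|}\sum_h\psi_{h(o)}\,G_h(I\cap W_h).
\]
It is tame if $|T|=O(1)$ and the functions $G_h$ are tame with a common constant.

Growing a placement outward from one node gives the following counts. Here $x,z$ are colors, $t$ is a node and $v$ is a vertex.
\begin{enumerate}
\item[(P1)] At most $(\Delta+1)^{|T|-1}$ placements have $h(t)=x$.
\item[(P2)] At most $|T|(\Delta+1)^{|T|}$ placements have $z\in W_h$.
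\item[(P3)] At most $|T|(\Delta+1)^{|T|-1}$ placements have both $z\in W_h$ and $h(t)\in L(v)$.
\end{enumerate}
For (P2) and (P3), start at a node placed in $N[z]$. In (P3), the node $t$ has at most one choice, because a closed neighborhood contains at most one color of $L(v)$.

Suppose $I$ and $I'$ differ in at most two colors. By (P2) and Cauchy--Schwarz,
\begin{equation}\label{eq:CS}
(F(I)-F(I'))^2\le2|T|\Big(1+\frac1\Delta\Big)^{|T|}\,\Delta^{-|T|}\sum_h\psi_{h(o)}^2\big(G_h(I)-G_h(I')\big)^2,
\end{equation}
and by (P1),
\begin{equation}\label{eq:mass}
\Delta^{-|T|}\sum_h\psi_{h(o)}^2\le\Big(1+\frac1\Delta\Big)^{|T|}\|\psi\|^2 .
\end{equation}

Such sums suffice to invert $\cL$ approximately on additive functions. We defer the proof to Appendix~\ref{app:poly}.

\begin{lem}\label{lem:poly}
\begin{enumerate}
\item[(a)] For a fixed polynomial $p$, the function $p(\cL)X_\psi$ equals $p(1)X_\psi$ plus $O(1)$ tame $T$-sums.
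\item[(b)] For each $\eta>0$ there is a polynomial $r$, depending only on $\eta$ and $\epsilon$, such that $r(0)=1$ and $\cE_\nu(r(\cL)X_\psi)\le\eta^2\|\psi\|^2$ for all $\psi$.
\end{enumerate}
\end{lem}

\subsection{Response to an External Field}

Given $\phi$, let $\bar\phi_v=\ell_v^{-1}\sum_{x\in L(v)}a_x\phi_x$, and define
\[
\xi_v=\Cov_\mu(X_\phi,U_v)-\E_\mu[(1+U_v)\bar\phi_v].
\]
We view $\xi$ as the function on colors with $\xi_x=\xi_{v(x)}$. By the Poincar\'e inequality and \eqref{eq:lin}, $\Var_\mu X_\phi=O(\|\phi\|^2)$. So \eqref{eq:U} gives $\sum_v\Cov_\mu(X_\phi,U_v)^2=O(\|\phi\|^2)$ by duality. Also $\bar\phi_v^2\le s^{-1}\sum_{x\in L(v)}\phi_x^2$ pointwise. Hence $\|\xi\|=O(\|\phi\|)$.

\begin{lem}\label{lem:resp}
Let $F=p(\cL)X_\psi$ for a fixed polynomial $p$. Then
\begin{align}
\cE_\mu(F)&\le9\,\cE_\nu(F)+o(\|\psi\|^2),\label{eq:I}\\
\Cov_\mu(X_\phi,\cL F)&=\Cov_\nu(X_{\phi+\xi},\cL F)+o(\|\phi\|\|\psi\|).\label{eq:II}
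\end{align}
\end{lem}

\begin{proof}
\emph{The gradient of $F$.} By Lemma~\ref{lem:poly}(a), $\nabla_xF$ is a sum of $O(1)$ expressions
\begin{equation}\label{eq:field}
\Delta^{1-|T|}\sum_{h:\,h(t)=x}\psi_{h(o)}G_h,
\end{equation}
where $t$ is a distinguished node of $T$ and the $G_h$ are tame. For $X_\psi$ the tree is a single node. For a tame tree sum, attach a new leaf $t$, placed at $x$, to the first node whose closed neighborhood contains $x$. Define
\[
g_x(I)=a_x(I)\,\nabla_xF\big(I\setminus L(v(x))\big),\qquad g_x^*(I)=a_x(I)\,(1-\one_x(I))\,\nabla_xF(I).
\]
Both have the form \eqref{eq:field} with the same trees. Their corresponding terms agree unless $I$ meets $W_h\cap L(v(x))$, which has probability $O(1/\Delta)$ under either model.

Let $w_x$ be the result of replacing every $\psi_{h(o)}G_h$ in \eqref{eq:field} by $|\psi_{h(o)}|$. By (P1) and Cauchy--Schwarz, $\|w\|=O(\|\psi\|)$. Comparing the two models term by term on windows gives
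\begin{equation}\label{eq:term}
\E_\mu g_x=\E_\nu g_x^*+o(w_x),\qquad\E_\mu g_x^2=\E_\nu(g_x^*)^2+o(w_x^2)=O(w_x^2).
\end{equation}
Given the other vertices, $F$ equals a constant plus $g_{\sigma_v}$. Hence $\cE_\mu(F)\le s^{-1}\sum_x\E_\mu g_x^2$. Since $1/s\le9\lambda_x$ and $\cE_\nu(F)=\sum_x\lambda_x\E_\nu(g_x^*)^2$, this proves \eqref{eq:I}.

\emph{The two generators.} Put $Y_v=\lambda_v\sum_{x\in L(v)}g_x$. On colorings,
\[
\cD F=\sum_{x\in\sigma}\nabla_xF-\sum_v(1+U_v)Y_v,\qquad\cL F=\sum_{x\in\sigma}\nabla_xF-\sum_x\lambda_xg_x^* .
\]
Therefore
\begin{equation}\label{eq:gen}
\cL F=\cD F+\sum_v(\E_\mu Y_v)\,U_v+R_1+R_2,
\end{equation}
where
\[
R_1=\sum_x\lambda_x(g_x-g_x^*),\qquad R_2=\sum_vU_v\,(Y_v-\E_\mu Y_v).
\]

\emph{The error terms.} We show that $R_1$ and $R_2$ have variance $o(\|\psi\|^2)$ under $\mu$. By the Poincar\'e inequality, it is enough to bound their Dirichlet forms. The function $R_1$ is a sum of $O(1)$ tame $T$-sums whose terms satisfy (T2). So \eqref{eq:CS} and \eqref{eq:mass} give $\cE_\mu(R_1)=o(\|\psi\|^2)$.

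Each $Y_v$ is a sum of tame $T$-sums restricted to placements with $h(t)\in L(v)$. Using (P3) in place of (P2) gains a factor $1/\Delta$ in \eqref{eq:CS}. Summing over $v$ and using (T1), \eqref{eq:mass} and the Poincar\'e inequality, we get
\begin{equation}\label{eq:Y}
\sum_v\Var_\mu Y_v=O(\|\psi\|^2/\Delta).
\end{equation}
Now write
\[
R_2(\sigma)-R_2(\sigma^u)=\sum_v\big(U_v(\sigma)-U_v(\sigma^u)\big)\big(Y_v(\sigma)-\E Y_v\big)+\sum_vU_v(\sigma^u)\big(Y_v(\sigma)-Y_v(\sigma^u)\big).
\]
The square of the first sum is at most $O(1/\Delta)\sum_{v\sim u}(Y_v-\E Y_v)^2$. After summing over $u$ and taking expectations, this is $o(\|\psi\|^2)$ by \eqref{eq:Y}. The second sum is an increment of tame $T$-sums in which the term of $h$ is multiplied by $U_{v(h(t))}(\sigma^u)$. The Cauchy--Schwarz step in \eqref{eq:CS}, followed by (T3) and \eqref{eq:mass}, bounds its total contribution by $o(\|\psi\|^2)$.

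\emph{The main terms.} Computing the conditional covariance at each vertex gives
\[
\Cov_\mu(X_\phi,\cD F)=\sum_x\lambda_x\phi_x\,\E_\mu[(1+U_{v(x)})g_x]-\sum_v\E_\mu[(1+U_v)\bar\phi_vY_v].
\]
In the first sum we may drop $U_{v(x)}$, by \eqref{eq:U} and \eqref{eq:term}. In the second we may replace $Y_v$ by its mean, by \eqref{eq:Y} and the pointwise bound on $\bar\phi_v$. Each step costs $o(\|\phi\|\|\psi\|)$. Taking the covariance of \eqref{eq:gen} with $X_\phi$ and recalling the definition of $\xi$, we obtain
\[
\Cov_\mu(X_\phi,\cL F)=\sum_x\lambda_x(\phi_x+\xi_x)\,\E_\mu g_x+o(\|\phi\|\|\psi\|).
\]
By \eqref{eq:term}, we may replace $\E_\mu g_x$ by $\E_\nu g_x^*$. The sum then becomes $\cE_\nu(X_{\phi+\xi},F)$, which proves \eqref{eq:II}.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:si}}

Fix $\eta>0$, and let $r$ be the polynomial from Lemma~\ref{lem:poly}(b). Put $F'=r(\cL)X_\psi$. By Lemma~\ref{lem:hc} and \eqref{eq:I},
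\[
\Var_\nu F'\le\gamma^{-1}\eta^2\|\psi\|^2,\qquad\Var_\mu F'\le M(9\eta^2+o(1))\|\psi\|^2 .
\]
Apply \eqref{eq:II} with $p(z)=(1-r(z))/z$, for which $\cL F=X_\psi-F'$. This gives
\[
\big|\Cov_\mu(X_\phi,X_\psi)-\Cov_\nu(X_{\phi+\xi},X_\psi)\big|\le(C\eta+o(1))\|\phi\|\|\psi\|,
\]
where $C$ depends only on $\epsilon$ and $M$. Since $\eta$ is arbitrary, the left side is $o(\|\phi\|\|\psi\|)$.

Now take $\psi=\phi-\xi$. A coloring uses exactly one color from each list, so $X_\xi$ is constant under $\mu$. Hence
\[
\Var_\mu X_\phi=\Cov_\nu(X_\phi+X_\xi,\,X_\phi-X_\xi)+o(\|\phi\|^2)
=\Var_\nu X_\phi-\Var_\nu X_\xi+o(\|\phi\|^2).
\]
By Lemma~\ref{lem:hc} and \eqref{eq:lin}, this is at most $4\|\phi\|^2/\gamma$ for large $\Delta$.

Finally, we may shift $\phi$ on each list so that $\E_\mu\phi_{\sigma_v}=0$. Then \eqref{eq:marg} gives $\|\phi\|^2\le3e^6\sum_v\Var_\mu\phi_{\sigma_v}$. The proposition follows with $\Lambda=12e^6/\gamma$. \qed

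\begin{thebibliography}{99}\small
\bibitem{AK} P. Alimonti and V. Kann. Some APX-completeness results for cubic graphs. \emph{Theoret. Comput. Sci.}, 2000.
\bibitem{ALO} N. Anari, K. Liu and S. Oveis Gharan. Spectral independence in high-dimensional expanders and applications to the hardcore model. arXiv:2001.00303.
\bibitem{CV} C. Carlson and E. Vigoda. Flip dynamics for sampling colorings: improving $(11/6-\varepsilon)$ using a simple metric. SODA 2025.
\bibitem{CDMPP} S. Chen, M. Delcourt, A. Moitra, G. Perarnau and L. Postle. Improved bounds for randomly sampling colorings via linear programming. SODA 2019; arXiv:1810.12980.
\bibitem{CFYZ} X. Chen, W. Feng, Y. Yin and X. Zhang. Rapid mixing of Glauber dynamics via spectral independence for all degrees. arXiv:2105.15005.
\bibitem{CL} X. Chen and K. Liu. A spectral local-to-global principle for spin systems on graphs with girth at least five. arXiv:2608.25491.
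\bibitem{CLMM} Z. Chen, K. Liu, N. Mani and A. Moitra. Strong spatial mixing for colorings on trees and its algorithmic applications. FOCS 2023.
\bibitem{CLV} Z. Chen, K. Liu and E. Vigoda. Optimal mixing of Glauber dynamics: entropy factorization via high-dimensional expansion. arXiv:2011.02075.
\bibitem{CLV2} Z. Chen, K. Liu and E. Vigoda. Spectral independence via stability and applications to Holant-type problems. arXiv:2106.03366.
\bibitem{DPP} M. Delcourt, G. Perarnau and L. Postle. Rapid mixing of Glauber dynamics for colorings below Vigoda's $11/6$ threshold. arXiv:1804.04025.
\bibitem{DP} Z. Dvo\v{r}\'ak and L. Postle. Correspondence coloring and its application to list-coloring planar graphs without cycles of lengths 4 to 8. \emph{J. Combin. Theory Ser. B}, 2018.
\bibitem{DFJ} M. Dyer, A. Frieze and M. Jerrum. On counting independent sets in sparse graphs. \emph{SIAM J. Comput.}, 2002.
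\bibitem{GSV} A. Galanis, D. \v{S}tefankovi\v{c} and E. Vigoda. Inapproximability for antiferromagnetic spin systems in the tree nonuniqueness region. \emph{J. ACM}, 2015.
\bibitem{Haqi} A. Haqi. Sampling line-graph colorings with constant extra colors. arXiv:2609.27440.
\bibitem{Jer} M. Jerrum. A very simple algorithm for estimating the number of $k$-colorings of a low-degree graph. \emph{Random Structures Algorithms}, 1995.
\bibitem{LP} D. Levin and Y. Peres. \emph{Markov Chains and Mixing Times}, second edition. AMS, 2017.
\bibitem{LO} A. Li and S. Oveis Gharan. Local-to-global theorems based on cones with applications to graph coloring. arXiv:2610.37721.
\bibitem{MP} M. Michelen and W. Perkins. Analyticity for classical gasses via recursion. \emph{Comm. Math. Phys.}, 2023.
\bibitem{Sly} A. Sly. Computational transition at the uniqueness threshold. FOCS 2010.
\bibitem{Vig} E. Vigoda. Improved bounds for sampling colorings. \emph{J. Math. Phys.}, 2000.
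\bibitem{Wei} D. Weitz. Counting independent sets up to the tree threshold. STOC 2006.
\bibitem{Yang} X. Yang. Glauber dynamics for sampling colorings: rapid mixing above $(1+1/e)\Delta$ via hidden hard-core models. arXiv:2611.04699.
\end{thebibliography}

\appendix

\section{Missing Proofs from Section~\ref{sec:prelim}}\label{app:prelim}

\begin{proof}[Proof of Lemma~\ref{lem:pair}]
If $u$ and $v$ are not adjacent, then $D_u$ and $D_v$ are commuting projections, so their product is positive semidefinite.

Suppose they are adjacent, and pin all other vertices. Given $\sigma_v$, the color $\sigma_u$ is uniform on a fixed set of size at least $s+1$ with at most one element removed. Any two such laws are at total variation distance at most $1/s$. So $P_u$ shrinks the oscillation of a function of $\sigma_u$ by a factor $1/s$, and symmetrically for $P_v$. Hence the eigenvalues of $P_uP_v$ on mean-zero functions are at most $s^{-2}$.

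By Jordan's lemma, the function space is an orthogonal sum of subspaces of dimension at most two that are invariant under both projections. On the one-dimensional subspaces the inner product is nonnegative. On the others, $D_u$ and $D_v$ project onto lines whose angle has cosine at most $1/s$. Summing over subspaces and averaging over the pinning, with Cauchy--Schwarz each time, gives the bound for adjacent vertices. Inequality \eqref{eq:curv} follows by expanding the square.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:step}]
Fix a vertex $v$, and let $\Pi$ be the conditional expectation given $\sigma_v$. On functions of $\sigma_v$, the operator $\Pi P_v$ is a Markov kernel. By \eqref{eq:basic} applied to the pinned instance, and \eqref{eq:marg}, it moves from $y$ to $x$ with probability
\[
\E[a_x/\ell_v\mid\sigma_v=y]\ge\frac{e^{-6}}{3\Delta}\ge c\,\mu(x\in\sigma),\qquad c=e^{-6}/9 .
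\]
Its nontrivial eigenvalues are therefore at most $1-c$. So on mean-zero functions $\|\Pi P_v\|\le\sqrt{1-c}$, and $\|\Pi+P_v\|\le1+\|\Pi P_v\|\le2-c/2$. It follows that
\[
\tfrac c2\Var f\le\E\Var(f\mid\sigma_v)+\|D_vf\|^2\le M_{n-1}\cE_\mu(f).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:hc}]
For a large integer $b$, replace each color $x$ by a clique of $b_x=\lceil bs\lambda_x\rceil\le b$ copies, and join the cliques of adjacent colors completely. Give every copy the activity $1/(bs)$. The new graph has maximum degree $D\le b(\Delta+1)$. Since $(D-1)^{D-1}/(D-2)^D>e/D$, the ratio of the activity to the critical value is at most $(\Delta+1)/(es)$. For large $\Delta$ this is at most $1-\delta$, with $\delta=\delta(\epsilon)>0$.

So the theorem of \cite{CFYZ} applies. The rates of the birth-and-death chain are at least the heat-bath rates, so this chain has spectral gap at least $\gamma$ on the new graph. The set of occupied cliques evolves as the birth-and-death chain on $H$ with activities $b_x/(bs)$, which inherits the gap. Now let $b\to\infty$.
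\end{proof}

\section{Proof of Lemma~\ref{lem:poly}}\label{app:poly}

\emph{Powers of $\cL$.} Fix $j\ge1$. Say that a $T$-sum has \emph{weight $w$ at level $i$} if $|G_h(S)|\le w(|S|+j)^i$ for all $h$ and $S$. We claim that for $1\le i\le j$, the function $\cL^iX_\psi-X_\psi$ is a sum of $T$-sums with $|T|\le i$ and total weight at most $22^i$ at level $i$.

First, $\cL X_\psi-X_\psi=-\sum_x\psi_x\lambda_xa_x(1-\one_x)$ is a $T$-sum on a single node, of weight $3$ at every level.

Next, apply $\cL$ to a $T$-sum of weight $w$ at level $i<j$. Only colors $x\in W_h$ have $\nabla_xG_h\ne0$. The death terms $\sum_x\one_x\nabla_xG_h$ give a $T$-sum of weight $2w$ at level $i+1$. For the birth terms, attach to $T$ a leaf placed at $x$, joined to the first node whose closed neighborhood contains $x$. This gives at most $j$ new tree sums, with terms bounded by
\[
\Delta\lambda_x\cdot2w(|S|+1+j)^i\le6ew(|S|+j)^i\le\frac{6ew}{j}(|S|+j)^{i+1}.
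\]
So the total weight is multiplied by at most $2+6e<19$. The claim follows from
\[
\cL^{i+1}X_\psi-X_\psi=(\cL X_\psi-X_\psi)+\cL(\cL^iX_\psi-X_\psi).
\]
For fixed $j$ the number of trees is bounded, which proves (a).

\emph{Moment bounds.} By reversibility, $\cE_\nu(G)=\sum_x\E_\nu[\one_x(\nabla_xG)^2]$. Thus a term of weight $w$ at level $j$ has
\[
\cE_\nu(G_h)\le4w^2\,\E_\nu(K+j)^{2j+1},\qquad K=|I\cap W_h| .
\]
By \eqref{eq:tail}, $\E_\nu2^K\le e^{6j}$, so this is at most $w^2(Cj)^{2j}$ for an absolute constant $C$. Combining \eqref{eq:CS}, \eqref{eq:mass}, \eqref{eq:lin} and the triangle inequality, we get, with a larger absolute constant $C$,
\begin{equation}\label{eq:mom}
\cE_\nu(\cL^jX_\psi)\le(Cj)^{2j}\|\psi\|^2\qquad\text{for all }j\ge1 .
\end{equation}

By the spectral theorem, there is a measure $\pi$ with $\cE_\nu(p(\cL)X_\psi)=\int p^2\,d\pi$ for all polynomials $p$. By Lemma~\ref{lem:hc} it is supported on $[\gamma,\infty)$. Expanding $\cosh(cz)$ and using \eqref{eq:lin} and \eqref{eq:mom} gives absolute constants $c,C'>0$ with
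\[
\int e^{cz}\,d\pi(z)\le C'\|\psi\|^2 .
\]

\emph{Choice of $r$.} The functions $p(z)e^{-cz/2}$, with $p$ a polynomial, are dense in $C_0[0,\infty)$. Indeed, a finite signed measure that annihilates all of them has a Laplace transform vanishing to infinite order at $c/2$, so the measure is zero.

Take a continuous function $f$ with $f(0)=1$ that vanishes on $[\gamma,\infty)$. For $\eta'\in(0,\frac12)$, choose a polynomial $p$ with $|p(z)-f(z)|\le\eta'e^{cz/2}$ for all $z\ge0$, and set $r=p/p(0)$. Then $r(0)=1$ and $\int r^2\,d\pi\le4C'\eta'^2\|\psi\|^2$. Taking $\eta'$ small enough proves (b). \qed

\end{document}
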